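\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}{\operatorname{av}_s}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}

\title{Likelihood ratios above the detection threshold:\\ normal approximation for arbitrary priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A signal with an arbitrary bounded prior is observed through a Gaussian or a Poisson channel. We prove that, conditionally on the signal, the log-likelihood ratio against pure noise is approximately normal at every signal-to-noise ratio where the minimum mean-square error does not drop abruptly. The bound is non-asymptotic, and its average over the signal-to-noise ratio decays polynomially, uniformly in the prior. The proof combines Stein's method with a time average of the posterior covariance. We deduce unconditional central limit theorems above the detection threshold in two models. For the spiked Wigner model with a bounded i.i.d.\ prior, the theorem holds outside a countable set of parameters and has an explicit variance; this confirms the order $\sqrt n$ anticipated by El Alaoui, Krzakala and Jordan. For sparse stochastic block models, it holds wherever the limiting relative entropy is positive and differentiable. With two symmetric communities, this is the whole region above the Kesten--Stigum threshold.
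\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $X$ be a random signal, observed in noise at signal-to-noise ratio $t$, and let $F_t$ be the logarithm of the likelihood ratio between the law of the observation and that of pure noise. Many high-dimensional models have a {\bf detection threshold}. Below it, $F_t$ is tight and its limit law is known \cite{EKJ,MNS,MSS}. Above it, $\E F_t$ is proportional to the size $n$ of the problem. The constant of proportionality has been studied extensively \cite{BDM,CKPZ,LM,YP}, but much less is known about the fluctuations. For the spiked Wigner model, El Alaoui, Krzakala and Jordan \cite[Section 3]{EKJ} note that concentration of measure bounds them by $\sqrt n$, and expect this order to be correct above the threshold.

We show that the fluctuations in this regime are Gaussian, for a reason that does not depend on the model. Theorem \ref{t:main} bounds the distance to normality, given the signal, by the decrease of the {\bf minimum mean-square error} over a short interval of signal-to-noise ratios. It assumes no independence, symmetry, convexity or decay of correlations for the prior.

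The proof uses {\bf Stein's method}. The Hessian of $F_t$ is essentially the posterior covariance. The usual estimate on this covariance is of order $\sqrt n$, which just fails to give a central limit theorem (CLT). However, a direction of large posterior variance is quickly resolved by further observations, so such directions decorrelate as $t$ increases. Averaging the covariance over $t$ therefore gains a power of $n$.

There are two main applications, both unconditional:
\begin{enumerate}
\item[(i)] in Section \ref{s:wigner}, a CLT with explicit variance for the spiked Wigner model with any bounded i.i.d.\ prior;
\item[(ii)] in Section \ref{s:sbm}, a CLT for sparse stochastic block models with any number of communities, assortative or not.
\end{enumerate}

\subsection{Structure of the paper}

Section \ref{ss:not} fixes the notation. The general results are stated in Section \ref{s:main} and proved in Section \ref{s:proofs}. The applications are stated in Sections \ref{s:wigner} and \ref{s:sbm}, and proved in Sections \ref{s:pw} and \ref{s:ps}.

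\subsection{Setup and notation}\label{ss:not}

\noindent\underline{\it Conventions.} We fix a constant $K\geq1$ and a size parameter $n\geq2$. The letters $c,C$ denote positive constants depending only on $K$; in Sections \ref{s:pw} and \ref{s:ps} they may depend on all fixed parameters. We write $Z$ for a standard normal variable and $d_W$ for the 1-Wasserstein distance. Let $\mu$ be a measure of full support on a finite set $\mathbb X$, whose cardinality plays no role. The inner product and norm of $L^2(\mu)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. The operator and Hilbert--Schmidt norms are $\|\cdot\|_{op}$ and $\|\cdot\|_{HS}$.

\smallskip
\noindent\underline{\it Channels.} Let $\theta$ be any random element, and let $X=X(\theta)\in L^2(\mu)$ have law $\pi$. We consider two kinds of observation process $(Y_s)_{s\geq0}$.
\begin{itemize}
\item[(G)] {\bf Gaussian channel.} Here $\mu$ is counting measure, $\|X\|^2\leq K^2n$, and $Y_s=sX+B_s$ for a standard Brownian motion $B$ independent of $\theta$.
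\item[(P)] {\bf Poisson channel.} Here $\mu(\mathbb X)\leq n$ and $K^{-1}\leq X\leq K$. Given $\theta$, the processes $Y_\cdot(x)$ are independent Poisson processes of rates $X(x)\mu(\{x\})$.
\end{itemize}
Pure noise means $X\equiv0$ in (G) and $X\equiv1$ in (P). The {\bf log-likelihood ratio} is
\[
F_s:=\log\int e^{\ell_s(\xi)}\pi(d\xi),\qquad
\ell_s(\xi):=\begin{cases}\langle\xi,Y_s\rangle-\frac s2\|\xi\|^2&\text{in (G)},\\[2pt]
\sum_xY_s(x)\log\xi(x)-s\int(\xi-1)\,d\mu&\text{in (P)}.\end{cases}
\]
The symbol $\E$ averages over both $\theta$ and $Y$. A subscript $\theta$ indicates conditioning on $\theta$.

\smallskip
\noindent\underline{\it Posterior quantities.} Let $\cG_s=\sigma(Y_r:r\leq s)$, and set
\[
m_s:=\E[X|\cG_s],\qquad \Sigma_s(x,y):=\Cov(X(x),X(y)\,|\,\cG_s),\qquad M_n(s):=\frac1n\E\|X-m_s\|^2 .
\]
We regard $\Sigma_s$ as a non-negative integral operator on $L^2(\mu)$. The function $M_n$ is non-increasing and bounded by $K^2$.

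\smallskip
\noindent\underline{\it Resampling operators.} Fix $\theta$. For $\rho\in[0,1]$, the operator $P_\rho$ averages a functional of $Y$ over a partial resampling of the noise. In (G), $B$ is replaced by $\rho B+\sqrt{1-\rho^2}B'$, with $B'$ an independent copy. In (P), each point is kept with probability $\rho$, and independent points are added at $1-\rho$ times the original rates. These Markov operators preserve $\Pp_\theta$. We put $\cR:=\int_0^1P_\rho\,d\rho$.

For a functional $U$ of $Y$, let $D_rU\in L^2(\mu)$ be its Malliavin derivative at time $r$ in (G). In (P), let $D_rU(y)$ be the change in $U$ when a point of type $y$ is added at time $r$. Then $D_rP_\rho=\rho P_\rho D_r$. If $W$ is a function of $Y_t$, then $D_rW=\mathbf 1_{r\leq t}\nabla W$, where $\nabla$ is the gradient in (G) and the vector of forward differences $(\nabla_x)_{x\in\mathbb X}$ in (P). In particular,
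\[
\nabla F_t=m_t\ \text{ in (G)},\qquad \nabla F_t=\log m_t\ \text{ in (P)}.
\]
Finally, $\langle u,v\rangle_\theta$ stands for $\langle u,v\rangle$ in (G) and for $\langle Xu,v\rangle$ in (P).

We use the following standard facts. See \cite[Chapters 2 and 5]{NP} for (G), and \cite[Theorem 3.1]{PSTU} and \cite{LPS} for (P).

\begin{lemma}\label{l:stein}
Let $W$ be a function of $Y_t$, smooth in case {\rm(G)}, such that $g:=\nabla W$ is bounded. Put $T:=t\langle g,\cR g\rangle_\theta$ and $V:=\Var_\theta W$. Then $V=\E_\theta T\geq t\langle\E_\theta g,\E_\theta g\rangle_\theta$. If $V>0$ then, under $\Pp_\theta$,
\[
d_W\big(W-\E_\theta W,\sqrt V Z\big)\leq V^{-1/2}\,\E_\theta|T-V|+V^{-1}tKn\sup|g|^3,
\]
and the last term can be omitted in {\rm(G)}. Moreover, the Poincar\'e inequality
\[
\Var_\theta U\leq\E_\theta\int_0^\infty\langle D_rU,D_rU\rangle_\theta\,dr
\]
holds for every square-integrable functional $U$ in the domain of $D$.
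\end{lemma}

\section{Main results}\label{s:main}

\subsection{A bound valid for every prior}

Fix $t\in(0,K]$. It will be useful to add a simple statistic to $F_t$. In (G), we call $H=H(\theta,Y_t)$ {\bf admissible} if it is affine in $Y_t$ and $\|\nabla H\|^2\leq K^2n$. In (P), we call it admissible if
\[
|\nabla_xH|\leq K\quad\text{and}\quad\int|\nabla_x\nabla_yH|\,\mu(dy)\leq K\qquad\text{for all }x\in\mathbb X .
\]
For $W:=F_t+H$, define
\[
v(\theta):=\frac{\Var_\theta W}{n},\qquad d(\theta):=d_W\Big(\frac{W-\E_\theta W}{\sqrt n},\ \sqrt{v(\theta)}\,Z\Big),
\]
where the distance is computed under $\Pp_\theta$. Our bound is expressed through
\[
\varepsilon_n(t):=M_n(t)-M_n(t+n^{-1/8})+n^{-1/8}\log^2n .
\]

\begin{theorem}\label{t:main}
For either channel, every prior and every admissible $H$,
\[
\E\big[d(\theta)^4\big]\leq C\,\varepsilon_n(t).
\]
\end{theorem}

\begin{remark}
Since $M_n$ is monotone and bounded,
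\begin{equation}\label{e:int}
\int_0^K\varepsilon_n(t)\,dt\leq Cn^{-1/8}\log^2n .
\end{equation}
Whatever the prior, the error is therefore polynomially small outside a set of values of $t$ of polynomially small measure. We have not tried to optimise the exponents.
\end{remark}

\subsection{Sequences of models}

Write $k_n(s):=\E F_s/n$ for the normalised relative entropy. It is a convex function of $s$, and a corner of its limit is called a {\bf first-order transition}. There are at most countably many of them.

\begin{corollary}\label{c:main}
Consider a sequence of models with the same $K$. Suppose that $k_n\to k$ on a neighbourhood of $t$ and that $k$ is differentiable at $t$. Then $d(\theta)\to0$ in probability for every sequence of admissible $H$. Moreover, for $H=0$,
\[
\liminf_{n\to\infty}\E v(\theta)\geq c\,k(t)^2/t .
\]
\end{corollary}

\begin{example}[Linear codes]
Let $X=\theta$ be uniform on an arbitrary subgroup of $\{-1,1\}^n$, observed through (G). The {\bf information density} is $\imath:=\ell_t(X)-F_t$. Its conditional law does not depend on $X$, and $H=-\ell_t(X)$ is admissible. Since $\E\langle X,X-m_t\rangle=nM_n(t)$, Lemma \ref{l:stein} and the Cauchy--Schwarz inequality give $\Var\imath\geq tnM_n(t)^2$. Hence
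\[
d_W\Big(\frac{\imath-\E\imath}{\sqrt{\Var\imath}},Z\Big)\leq\frac{C\,\varepsilon_n(t)^{1/4}}{\sqrt t\,M_n(t)}
\]
for every non-trivial binary linear code, and \eqref{e:int} controls the numerator. The same symmetry removes the conditioning for spiked tensors with Rademacher prior, and for Gaussian spin glasses on the Nishimori line of any graph.
\end{example}

\begin{example}[Differentiability cannot be dropped]
In (G), let $X$ be uniform on $\lceil e^{n/2}\rceil$ orthogonal vectors of norm $\sqrt n$, and take $t=1$. The true vector contributes $(1+o(1))e^{\sqrt nZ}$ to $e^{F_1}$. The contribution of the others has mean at most $1$, and its largest term exceeds $n^{-C}$ with high probability. Thus $F_1/\sqrt n$ converges in law to $\max(Z,0)$.
\end{example}

\subsection{Literature review}

Limit laws for likelihood ratios below the threshold go back to the CLT of Aizenman, Lebowitz and Ruelle \cite{ALR}. See \cite{OMH,EKJ,CHL} for spiked matrices and \cite{MNS,MSS} for block models. In these results the fluctuations are of order one.

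Above the threshold, the closest result known to us is that of Baik and Lee \cite{BL} for the spherical prior. In that case the likelihood ratio is a function of the eigenvalues, and random matrix theory applies. Dey and Kang \cite{DK} study fluctuations in the related Ising spin glass with ferromagnetic interaction. Camilli, Contucci and Mingione \cite{CCM} prove a CLT for overlaps on the Nishimori line. For general priors and codes we know only of concentration bounds, as in \cite{PV}.

CLTs at scale $\sqrt n$ are known for several other free energies: mixed even $p$-spin models in a field \cite{CDP}, the random field Ising model \cite{Cha19}, and the Ising model on sparse random graphs \cite{CKR}. Each proof uses the structure of its model. As in \cite{CDP}, we reduce the CLT to the concentration of an overlap between two correlated systems. We bound its variance in the manner of the second-order Poincar\'e inequalities of \cite{Cha09,NPR,LPS}.

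In the Gaussian case, the two estimates on the posterior covariance in Lemma \ref{l:cov} are familiar from stochastic localisation \cite{Eld,EM}. The new step is to combine them at three different times (Lemma \ref{l:gamma}), and to apply the Poincar\'e inequality after averaging over time.

\section{An application to the spiked Wigner model}\label{s:wigner}

Let $\theta_1,\dots,\theta_n$ be i.i.d.\ with a law $P$ of bounded support. One observes $\sqrt{t/n}\,\theta_i\theta_j+Z_{ij}$ for $i<j$, with independent standard normal $Z_{ij}$. Up to a factor $\sqrt t$, this is channel (G) with $X(ij)=\theta_i\theta_j/\sqrt n$.

We use two known facts. First, by \cite{BDM,LM},
\begin{equation}\label{e:rs}
k_n(t)\to k(t):=\max_{q\geq0}\Big\{\E\log\int e^{x(tq\theta_1+\sqrt{tq}Z)-tqx^2/2}P(dx)-\frac{tq^2}4\Big\}.
\end{equation}
The detection threshold is $t_c:=\sup\{t\geq0:k(t)=0\}$; see \cite{EKJ}. Second, by \cite{LM}, if $k$ is differentiable at $t$, then the maximiser $q$ is unique, and a posterior sample $\sigma$ satisfies
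\begin{equation}\label{e:lm}
\Big(\frac1n\sum_{i=1}^n\sigma_i\theta_i\Big)^2\to q^2\quad\text{in probability}.
\end{equation}

Fix such a $t>t_c$, so that $q>0$, and put
\[
\zeta(y):=\int e^{xy-tqx^2/2}P(dx),\qquad \eta:=\zeta'/\zeta,\qquad\psi(a):=\E\log\zeta(tqa+\sqrt{tq}Z).
\]
For $|u|\leq q$, let $\Psi(u):=\E[\eta(tq\theta_1+G)\,\eta(tq\theta_1+G')]$. Here $(G,G')$ is a centred Gaussian pair, independent of $\theta_1$, with variances $tq$ and covariance $tu$.

The first- and second-order conditions at the maximum in \eqref{e:rs} read $\Psi(q)=q$ and $t\,\E[\eta'(tq\theta_1+G)^2]\leq1$. Since $\Psi'(u)=t\,\E[\eta'(tq\theta_1+G)\eta'(tq\theta_1+G')]$, the function $\Psi$ is a $1$-Lipschitz map of $[-q,q]$ to itself. Hence, for $\rho\in[0,1)$, the equation $u=\Psi(\rho u)$ has a unique solution $u_\rho$ in this interval.

\begin{theorem}\label{t:wigner}
Let $t>t_c$ be a point of differentiability of $k$; this excludes at most countably many values. Then
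\[
\frac{\Var F_t}{n}\to s^2:=\frac t2\int_0^1u_\rho^2\,d\rho+\Var\psi(\theta_1)>0,
\]
and $(F_t-\E F_t)/\sqrt n$ converges in law to $sZ$.
\end{theorem}

\section{An application to sparse block models}\label{s:sbm}

Let $p$ be a probability vector on $\{1,\dots,L\}$ and $Q$ a symmetric $L\times L$ matrix, both with positive entries, such that $p^{\mathsf T}Qp=1$. Draw i.i.d.\ labels $\theta_1,\dots,\theta_n$ from $p$. Join each pair $i,j$ independently with probability $tQ(\theta_i,\theta_j)/n$, so that $t$ is the average degree. Let $\Lambda_n(t)$ be the log-likelihood ratio of this {\bf stochastic block model} against the Erd\H os--R\'enyi graph $G(n,t/n)$, evaluated on a sample of the block model.

\begin{theorem}\label{t:sbm}
Let $n\to\infty$ along a sequence on which $\E\Lambda_n(\cdot)/n$ converges pointwise to a function $k$. If $k(t)>0$ and $k$ is differentiable at $t$, then $cn\leq\Var\Lambda_n(t)\leq Cn$ for large $n$, and
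\[
\frac{\Lambda_n(t)-\E\Lambda_n(t)}{\sqrt{\Var\Lambda_n(t)}}\to Z\quad\text{in law}.
\]
\end{theorem}

Every sequence has a subsequence on which $k$ exists, and $k$ is convex (see Section \ref{ss:pois}). For symmetric disassortative models the full sequence converges \cite{CKPZ}. With two symmetric communities there are no exceptional degrees.

\begin{theorem}\label{t:two}
Let the labels be uniform on $\{-1,1\}$, and let $Q(a,b)=1+\beta ab$ with $0<|\beta|<1$. The conclusions of Theorem \ref{t:sbm} hold along the full sequence for every $t$ such that $t\beta^2>1$.
\end{theorem}

\begin{remark}
Below the weak recovery threshold, the asymptotic power of the optimal test was found in \cite{MSS}. Theorem \ref{t:sbm} gives the counterpart above it. Among tests of power at least $1-\alpha$, with $\alpha\in(0,1)$, the smallest false-alarm probability is
\[
\exp\Big(-\E\Lambda_n(t)-\Phi^{-1}(\alpha)\sqrt{\Var\Lambda_n(t)}+o(\sqrt n)\Big),
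\]
where $\Phi$ is the normal distribution function. Indeed, the null probability of $\{\Lambda_n\geq\gamma\}$ is at most $e^{-\gamma}$, while that of any event $A$ is at least $e^{-\gamma}\Pp(A,\Lambda_n\leq\gamma)$. Theorem \ref{t:wigner} gives the same expansion for spiked matrices.
\end{remark}

\section{Proofs of the general results}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:main}}

\subsubsection{Introduction}

Put $\delta:=n^{-1/8}$, $\Delta:=M_n(t)-M_n(t+\delta)$ and $\varepsilon:=\varepsilon_n(t)$. Write $\av$ for the average over $s\in[t,t+\delta]$. Let $g=\nabla W$ and $T$ be as in Lemma \ref{l:stein}. We have $\|g\|\leq C\sqrt n$, and in (P) also $|g|\leq C$.

Set $e:=\E_\theta|T/n-v(\theta)|$. Lemma \ref{l:stein} and the trivial bound give
\[
d(\theta)\leq\min\Big\{2\sqrt{v(\theta)},\ \frac e{\sqrt{v(\theta)}}+\frac{C}{v(\theta)\sqrt n}\Big\}\leq C\big(e^{1/2}+n^{-1/6}\big).
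\]
It therefore suffices to prove that
\begin{equation}\label{e:goal}
\E\Var_\theta T\leq Cn^2\varepsilon .
\end{equation}

\subsubsection{Auxiliary lemma}

\begin{lemma}\label{l:cov}
For either channel,
\begin{align}
\E\int_t^{t+\delta}\|\Sigma_s\|_{HS}^2\,ds&\leq Kn\Delta,\label{e:hs}\\
\big\|\E[\Sigma_s|\cG_r]\big\|_{op}&\leq\min\Big\{K^2n,\frac K{s-r}\Big\},\qquad r<s.\label{e:op}
\end{align}
In {\rm(P)}, the quantities $A(x):=\int_t^{t+\delta}\!\int\Sigma_s(x,y)^2\mu(dy)\,ds$ satisfy $\E\int A^2d\mu\leq Cn$.
\end{lemma}

\begin{proof}
The process $m$ is a bounded $(\cG_s)$-martingale, so
\begin{equation}\label{e:mart}
\E\|m_s-m_t\|^2=n\big(M_n(t)-M_n(s)\big)\leq n\Delta,\qquad s\in[t,t+\delta].
\end{equation}
We use the usual filtering equations \cite{LS}. In (G), $dm_s=\Sigma_s(dY_s-m_s\,ds)$, and $Y_s-\int_0^sm_r\,dr$ is a $(\cG_s)$-Brownian motion. It\^o's isometry gives \eqref{e:hs}.

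In (P), points of type $y$ have $(\cG_s)$-intensity $m_{s-}(y)\mu(\{y\})$. By Bayes' formula, such a point changes $m(x)$ by $\Sigma_{s-}(x,y)/m_{s-}(y)$. The predictable quadratic variation of $m(x)$ thus has density $\int\Sigma_s(x,y)^2m_s(y)^{-1}\mu(dy)$. Writing $a_s(x):=\int\Sigma_s(x,y)^2\mu(dy)$, we get
\[
\E\Big[\int_r^{t+\delta}a_s(x)\,ds\,\Big|\,\cG_r\Big]\leq K\,\E\big[(m_{t+\delta}(x)-m_r(x))^2\,\big|\,\cG_r\big]\leq K^3 .
\]
The first inequality, with $r=t$, gives \eqref{e:hs}. The second gives
\[
\E A(x)^2=2\,\E\int_t^{t+\delta}a_r(x)\int_r^{t+\delta}a_s(x)\,ds\,dr\leq2K^3\,\E A(x)\leq2K^6 .
\]

To prove \eqref{e:op}, let $\|u\|=1$. Then $\E[\langle u,\Sigma_su\rangle|\cG_r]$ is the smallest mean-square error, conditionally on $\cG_r$, of a $\cG_s$-measurable estimator of $\langle u,X\rangle$. The estimator $0$ has error at most $K^2n$. The estimator $(s-r)^{-1}\sum_xu(x)(Y_s(x)-Y_r(x))$ is unbiased given $\theta$ and $\cG_r$, with variance at most $K/(s-r)$.
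\end{proof}

\subsubsection{Step 1 -- averaging the posterior covariance}

\begin{lemma}\label{l:gamma}
Let $\Gamma:=\sup_{\|w\|\leq1}\av\|\Sigma_sw\|$. Then $\E\Gamma^2\leq Cn\varepsilon$.
\end{lemma}

\begin{proof}
Put $\bar\Sigma:=\av\Sigma_s$ and $S:=\av\|\Sigma_s\|_{HS}$. By \eqref{e:hs}, $\E S^2\leq Kn\Delta/\delta$. Since $\Sigma_s$ is non-negative, $\|\Sigma_sw\|^2\leq\|\Sigma_s\|_{HS}\langle w,\Sigma_sw\rangle$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{e:g1}
\Gamma^2\leq S\,\|\bar\Sigma\|_{op}.
\end{equation}
The trace of a product of three self-adjoint real operators does not depend on their order. Hence
\[
\|\bar\Sigma\|_{op}^3\leq\Tr\bar\Sigma^3=\frac6{\delta^3}\int_{t<r<s<u<t+\delta}\Tr(\Sigma_r\Sigma_s\Sigma_u)\,dr\,ds\,du .
\]
Conditioning on $\cG_s$ and applying \eqref{e:op} to the last factor, we obtain
\[
\E\Tr(\Sigma_r\Sigma_s\Sigma_u)\leq\E\big[\|\Sigma_r\|_{HS}\|\Sigma_s\|_{HS}\big]\min\Big\{K^2n,\frac K{u-s}\Big\}.
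\]
The integral of the minimum over $u$ is at most $C\log n$. Consequently,
\[
\E\|\bar\Sigma\|_{op}^3\leq\frac{C\log n}\delta\,\E S^2\leq\frac{Cn\Delta\log n}{\delta^2}.
\]
By \eqref{e:g1} and the inequalities of H\"older and Young,
\[
\E\Gamma^2\leq(\E S^2)^{1/2}\big(\E\|\bar\Sigma\|_{op}^3\big)^{1/3}\leq Cn\,\Delta^{5/6}\Big(\frac{\log^2n}{n\delta^7}\Big)^{1/6}\leq Cn\Big(\Delta+\frac{\log^2n}{n\delta^7}\Big).
\]
Since $n\delta^7=n^{1/8}$, this is the claim.
\end{proof}

\subsubsection{Step 2 -- averaging the gradient}

Let $\bar m:=\av m_s$. Define $\bar g:=\bar m+\nabla H$ in (G) and $\bar g:=\log\bar m+\nabla H$ in (P), and put $\bar T:=t\langle\bar g,\cR\bar g\rangle_\theta$. By \eqref{e:mart}, $\E\|g-\bar g\|^2\leq Cn\Delta$. Moreover,
\[
|T-\bar T|\leq C\sqrt n\,\big(\|g-\bar g\|+\cR\|g-\bar g\|\big).
\]
As $\cR$ is a contraction on $L^2(\Pp_\theta)$, it follows that $\E(T-\bar T)^2\leq Cn^2\Delta$.

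The functional $\bar T$ depends only on $(Y_s)_{s\leq t+\delta}$. By the Poincar\'e inequality, \eqref{e:goal} therefore follows once we show that
\begin{equation}\label{e:goal2}
\E\|D_r\bar T\|^2\leq Cn^2\varepsilon\qquad\text{for all }r\leq t+\delta .
\end{equation}

\subsubsection{Step 3 -- conclusion for the Gaussian channel}

Here $D_r\bar g=\av\mathbf 1_{s\geq r}\Sigma_s$, an operator of norm at most $\Gamma$. Hence $D_r\cR\bar g=\int_0^1\rho P_\rho D_r\bar g\,d\rho$ has norm at most $\cR\Gamma$. The product rule gives $\|D_r\bar T\|\leq C\sqrt n\,(\Gamma+\cR\Gamma)$, and \eqref{e:goal2} follows from Lemma \ref{l:gamma}.

\subsubsection{Step 4 -- conclusion for the Poisson channel}

Fix $r$, and write $\partial_yU:=D_rU(y)$. By Bayes' formula,
\[
b_y(x):=\partial_y\bar m(x)=\av\mathbf 1_{s\geq r}\frac{\Sigma_s(x,y)}{m_s(y)},\qquad\text{so that}\qquad\|b_y\|^2\leq\frac{K^2A(y)}\delta .
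\]
Since $1+b_y/\bar m\in[K^{-2},K^2]$, we have $|\partial_y\log\bar m-b_y/\bar m|\leq Cb_y^2$ and $|\partial_y\log\bar m|\leq C|b_y|$. Together with the admissibility of $H$, this gives
\begin{equation}\label{e:p1}
\|\partial_y\bar g\|^2\leq C\big(A(y)/\delta+1\big).
\end{equation}
It also gives, for every function $w$ with $|w|\leq1$,
\[
|\langle\partial_y\bar g,w\rangle|\leq K\av\big|\Sigma_s(w/\bar m)\big|(y)+C\big(A(y)/\delta+1\big).
\]
The function $w/\bar m$ does not depend on $s$ and has norm at most $K\sqrt n$. By Minkowski's inequality and the definition of $\Gamma$,
\begin{equation}\label{e:p2}
\sup_{|w|\leq1}\int\langle\partial_y\bar g,w\rangle^2\mu(dy)\leq C\,\Xi,\qquad\Xi:=n\Gamma^2+\delta^{-2}\int A^2d\mu+n .
\end{equation}

The product rule for differences reads
\[
t^{-1}\partial_y\bar T=\langle\partial_y\bar g,\cR\bar g\rangle_\theta+\langle\bar g,\partial_y\cR\bar g\rangle_\theta+\langle\partial_y\bar g,\partial_y\cR\bar g\rangle_\theta,
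\]
where $\partial_y\cR\bar g=\int_0^1\rho P_\rho\partial_y\bar g\,d\rho$. We bound the squared $L^2(\mu(dy))$-norm of each term.
\begin{itemize}
\item The function $X\cR\bar g$ is bounded and does not depend on $y$. By \eqref{e:p2}, the first term contributes at most $C\Xi$.
\item For the second term, apply Jensen's inequality, and then \eqref{e:p2} to the resampled observations with $w$ proportional to $X\bar g$. The contribution is at most $C\cR\Xi$.
\item The third term is at most $C(\|\partial_y\bar g\|^2+\cR\|\partial_y\bar g\|^2)$ in absolute value. By \eqref{e:p1}, it contributes at most $C(\Xi+\cR\Xi)$.
\end{itemize}
Lemmas \ref{l:cov} and \ref{l:gamma} now give $\E\|D_r\bar T\|^2\leq C\,\E\Xi\leq C(n^2\varepsilon+n^{5/4})$. This proves \eqref{e:goal2}.\qed

\subsection{Proof of Corollary \ref{c:main}}

Let $\phi(x):=x\log x-x+1$. The classical formulae for the relative entropy \cite{LS} give
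\begin{equation}\label{e:der}
k_n'(s)=\frac{\E\|m_s\|^2}{2n}\ \text{ in (G)},\qquad k_n'(s)=\frac1n\,\E\int\phi(m_s)\,d\mu\ \text{ in (P)}.
\end{equation}
Since $m$ is a martingale and $\phi''\geq1/K$ on $[K^{-1},K]$,
\[
0\leq M_n(r)-M_n(s)\leq2K\big(k_n'(s)-k_n'(r)\big),\qquad r<s.
\]
In particular $k_n$ is convex. Differentiability of $k$ at $t$ then implies $k_n'(t_n)\to k'(t)$ whenever $t_n\to t$. Hence $\varepsilon_n(t)\to0$, and Theorem \ref{t:main} gives the first assertion.

Now let $H=0$. Put $w:=X$ in (G) and $w:=X-1$ in (P). In (G), $\E\langle w,g\rangle=\E\|m_t\|^2$. In (P),
\[
\E\langle w,g\rangle=\E\int(m_t-1)\log m_t\,d\mu\geq\E\int\phi(m_t)\,d\mu.
\]
In both cases $\E\langle w,g\rangle\geq nk_n'(t)\geq nk_n(t)/t$. Lemma \ref{l:stein} and the Cauchy--Schwarz inequality give $v(\theta)\geq ctn^{-2}(\E_\theta\langle w,g\rangle)^2$. Averaging over $\theta$ yields $\E v(\theta)\geq ck_n(t)^2/t$.\qed

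\section{Proof of the result on the spiked Wigner model}\label{s:pw}

We have to show that $\E_\theta F_t$ is asymptotically a sum of independent terms and that $v(\theta)$ is asymptotically constant. Both facts come from a cavity computation of the kind used in \cite{LM,Pan}. In this section $F:=F_t$, and single angle brackets denote posterior averages.

\subsection{A cavity lemma}

Let $F^{(i)}$ be the log-likelihood ratio of the observations that do not involve the index $i$. Put $\xi_i:=F-F^{(i)}$, and let $\chi_i$ be the average of $\xi_i$ over the noise in row $i$.

\begin{lemma}\label{l:cav}
We have $\E_\theta\xi_1^2\leq C$ and $\E(\chi_1-\psi(\theta_1))^2\to0$.
\end{lemma}

\begin{proof}
Fix $J\geq1$. Let $\langle\cdot\rangle'$ be the posterior of $(\theta_j)_{j>J}$ given the observations among these indices, and let $R(\sigma,\sigma'):=n^{-1}\sum_{j>J}\sigma_j\sigma_j'$. The full posterior of these coordinates is $\langle\,\cdot\,f\rangle'/\langle f\rangle'$, where
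\[
f(\sigma):=\int\exp\Big(\sum_{i\leq J}\Big[x_i\big(t\theta_iR(\sigma,\theta)+G_i(\sigma)\big)-\frac t2x_i^2R(\sigma,\sigma)\Big]+r_n(x)\Big)P^{\otimes J}(dx).
\]
The $G_i$ are independent centred Gaussian fields with covariance $tR$, independent of $\theta$ and $\langle\cdot\rangle'$. The term $r_n$ comes from pairs inside $\{1,\dots,J\}$; it is of order $n^{-1/2}$ and has Gaussian tails. Given $\theta$ and $\sigma$, all moments of $f$ and $1/f$ are bounded. For $J=1$ we have $\xi_1=\log\langle f\rangle'$, so all conditional moments of $\xi_1$ are bounded.

The density $f/\langle f\rangle'$ and its inverse have bounded moments. By the Cauchy--Schwarz inequality, a sequence of events therefore has vanishing probability under $\E\langle\cdot\rangle'$ if and only if it does under $\E\langle\cdot\rangle$. In particular, \eqref{e:lm} holds for $\langle\cdot\rangle'$.

\smallskip
\emph{The overlaps.} Let $\sigma^0:=\theta$, and let $\sigma^1,\sigma^2,\dots$ be independent samples from $\langle\cdot\rangle'$. This sequence, restricted to the coordinates $j>J$, is exchangeable. Pass to a subsequence along which the array $R(\sigma^l,\sigma^{l'})$ converges in law. In the limit, the diagonal entries equal $\E\theta_1^2$ and the others equal $\pm q$.

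By the Dovbysh--Sudakov theorem \cite[Chapter 1]{Pan}, the off-diagonal entries are the inner products of i.i.d.\ samples $h_0,h_1,\dots$ from a random measure on a separable Hilbert space. By continuity, any two points of its support, equal or not, have inner product $\pm q$. The support is therefore contained in $\{h_0,-h_0\}$. Let $w$ be the mass of $h_0$. There are at most two atoms and $h_0$ is itself a sample, so $\E[1/w]\leq2$.

\smallskip
\emph{The cavity fields.} Write $h_l=s_lh_0$ with $s_l=\pm1$. The variables $G_i(\sigma^l)$ converge jointly in law to
\[
s_l\sqrt{tq}\,Z_i+\sqrt{t(\E\theta_1^2-q)}\,Z_{il},
\]
with independent standard normal $Z_i,Z_{il}$. Averages under $\langle\cdot\rangle'$ of $f$, or of $f$ times a bounded function, are approximated in $L^2$ by empirical averages over finitely many samples, uniformly in $n$. With $y_i:=tq\theta_i+\sqrt{tq}Z_i$, it follows that
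\begin{equation}\label{e:cav}
\Big(\langle f\mathbf 1_{R(\sigma,\theta)>0}\rangle',\ \langle f\mathbf 1_{R(\sigma,\theta)\leq0}\rangle'\Big)\to\Big(w\prod_{i\leq J}\zeta(y_i),\ (1-w)\prod_{i\leq J}\zeta(-y_i)\Big)
\end{equation}
in law, jointly with $\theta_1,\dots,\theta_J$. Here $w$ is independent of the $y_i$.

\smallskip
\emph{The sign.} Suppose that $\zeta$ is not even. The variable $y_1$ has density $\zeta$ with respect to the law of $\sqrt{tq}Z$, so $\kappa:=\E\sqrt{\zeta(-y_1)/\zeta(y_1)}<1$. Apply \eqref{e:cav} and the inequality $b/(a+b)\leq\sqrt{b/a}$. The upper limit of the probability that a sample from the full posterior has negative overlap with $\theta$ is then at most
\[
\E\sqrt{(1-w)/w}\;\kappa^J\leq\kappa^J .
\]
Since $J$ is arbitrary, this probability tends to $0$. The same is true under $\langle\cdot\rangle'$, and so $w=1$.

\smallskip
\emph{Conclusion.} Take $J=1$. Either $\zeta$ is even or $w=1$, and in both cases $\xi_1\to\log\zeta(y_1)$ in law. Let $\xi_1'$ be obtained by resampling the noise in the first row. The same argument gives
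\[
(\theta_1,\xi_1,\xi_1')\to\big(\theta_1,\log\zeta(y_1),\log\zeta(y_1')\big)\quad\text{in law},
\]
with $y_1,y_1'$ independent given $\theta_1$. By uniform integrability,
\[
\E(\chi_1-\psi(\theta_1))^2=\E\big[(\xi_1-\psi(\theta_1))(\xi_1'-\psi(\theta_1))\big]\to0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:wigner}}

\subsubsection{Step 1 -- the conditional mean and variance}

We use the Efron--Stein inequality in the form $\Var U\leq\sum_i\E(U-U_i)^2$, where $U$ is a function of $\theta$ and $U_i$ is any function of $(\theta_j)_{j\neq i}$.

First take $U=\E_\theta F-\sum_j\psi(\theta_j)$ and $U_i=\E_\theta F^{(i)}-\sum_{j\neq i}\psi(\theta_j)$. Then $U-U_i=\E_\theta\chi_i-\psi(\theta_i)$, and Lemma \ref{l:cav} gives
\begin{equation}\label{e:mean}
\Var\Big(\E_\theta F-\sum_j\psi(\theta_j)\Big)=o(n).
\end{equation}

Next take $U=\Var_\theta F$ and $U_i=\Var_\theta F^{(i)}$. Then
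\[
U-U_i=\Var_\theta\xi_i+2\Cov_\theta\big(\chi_i-\psi(\theta_i),F^{(i)}\big).
\]
The Poincar\'e inequality gives $U_i\leq Cn$, so $\E(U-U_i)^2=o(n)$ by Lemma \ref{l:cav}. Hence
\begin{equation}\label{e:var}
\Var v(\theta)\to0 .
\end{equation}

\subsubsection{Step 2 -- the limit of $\E v(\theta)$}

Fix $\rho\in[0,1)$. Let $\sigma$ be a posterior sample given $Y$, and $\tau$ a posterior sample given its $\rho$-resampled version. Now let $R$ denote the overlap over all $n$ coordinates. The identity $V=\E_\theta T$ of Lemma \ref{l:stein} reads
\begin{equation}\label{e:ev}
\E v(\theta)=\frac t2\int_0^1\E\langle R(\sigma,\tau)^2\rangle\,d\rho+O(1/n).
\end{equation}

Put $\hat\sigma:=\operatorname{sign}(R(\sigma,\theta))\,\sigma$, and define $\hat\tau$ in the same way. We apply the proof of Lemma \ref{l:cav}, with $J=1$, to both systems. Under $\langle\cdot\rangle'$, the overlap of two independent copies of $\hat\sigma$ tends to $q$. The covariance matrix of $\hat\sigma$ therefore has Hilbert--Schmidt norm $o(n)$ in probability, and the same holds for $\hat\tau$. Hence
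\[
R(\hat\sigma,\hat\tau)-R(\langle\hat\sigma\rangle',\langle\hat\tau\rangle')\to0
\]
in probability under the cavity posteriors, and so also under the full ones.

Let $u\in[-q,q]$ be a subsequential limit in law of this overlap. Given $u$, the limiting fields $y_1,y_1'$ of the two systems have Gaussian parts with covariance $t\rho u$. The posterior means of $\hat\sigma_1$ and $\hat\tau_1$ converge jointly in law to $\eta(y_1)$ and $\eta(y_1')$; here we use that $\eta$ is odd unless $w=1$. By symmetry among the indices, for every continuous $\varphi$,
\[
\E[u\varphi(u)]=\lim\E\big\langle R(\hat\sigma,\hat\tau)\,\varphi(R(\hat\sigma,\hat\tau))\big\rangle=\lim\E\big\langle\hat\sigma_1\hat\tau_1\,\varphi(R(\hat\sigma,\hat\tau))\big\rangle=\E[\Psi(\rho u)\varphi(u)].
\]
Thus $u=\Psi(\rho u)$ almost surely, that is, $u=u_\rho$. By \eqref{e:ev} and dominated convergence, $\E v(\theta)\to v_\infty:=\frac t2\int_0^1u_\rho^2\,d\rho$.

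\subsubsection{Concluding argument}

Corollary \ref{c:main} shows that $v_\infty>0$. Together with \eqref{e:var}, it also shows that the conditional law of $(F-\E_\theta F)/\sqrt n$ converges in probability to that of $\sqrt{v_\infty}Z$. The variable $(\E_\theta F-\E F)/\sqrt n$ is a function of $\theta$. By \eqref{e:mean} and the classical CLT, it is asymptotically normal with variance $\Var\psi(\theta_1)$. The two parts are orthogonal and asymptotically independent, which proves the theorem.\qed

\section{Proofs of the results on block models}\label{s:ps}

\subsection{Proof of Theorem \ref{t:sbm}}

\subsubsection{Step 1 -- reduction to the Poisson channel}\label{ss:pois}

Let $\mathbb X$ be the set of pairs of vertices, each of mass $1/n$, and let $X(ij)=Q(\theta_i,\theta_j)$. Channel (P) then produces a multigraph $Y_t$. Adding one edge changes $F_t$ by at most $\log K$.

Evaluated on the same simple graph with $e$ edges, $\Lambda_n(t)$ and $F_t$ differ by at most $C(1+e/n)$, because $\log(1-x)=-x+O(x^2)$. Couple the Bernoulli and Poisson edge variables independently over pairs, with mean-square difference $O(n^{-2})$ for each pair. Then
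\[
\E(\Lambda_n(t)-F_t)^2\leq C .
\]
It is thus enough to treat $F:=F_t$, and we have $k_n\to k$. The functions $k_n$ are convex and uniformly Lipschitz by \eqref{e:der}, which justifies the comment after the theorem.

Generate the multigraph from the labels and from one independent uniform variable per pair. Resampling $\theta_i$ and the variables of the pairs $ij$, $j<i$, changes only edges at $i$. It therefore changes $F$ by an amount bounded in $L^4$. Burkholder's inequality gives
\begin{equation}\label{e:l4}
\E(F-\E F)^4\leq Cn^2 .
\end{equation}
By Corollary \ref{c:main}, $\Var F\geq n\,\E v(\theta)\geq cn$ for large $n$. Since \eqref{e:l4} provides uniform integrability, it remains to prove the following. Every subsequence has a further subsequence along which $F/\sqrt n$, after a deterministic centring, converges to a normal law.

\subsubsection{Step 2 -- a joint limit for fixed community sizes}

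Let $N=(N_a)$ be the vector of community sizes, and let $I_a$ be the number of isolated vertices with label $a$. The conditional law of $(F,I)$ given $\theta$ depends only on $N$.

Every linear combination $H$ of the $I_a$ is admissible, after enlarging $K$. Indeed, $\nabla_x\nabla_yH$ vanishes unless the pairs $x,y$ share a vertex, and such $y$ have total mass at most $2$.

Apply Corollary \ref{c:main} to a countable dense set of these combinations. Since $\Pp(|N-np|\leq2\sqrt n)\geq3/4$, a diagonal argument gives deterministic sizes $N^0$, with $|N^0-np|\leq2\sqrt n$, for which all the corresponding distances tend to $0$. Write $\Pp_0,\E_0$ for conditioning on $N=N^0$. The conditional variances of $F$ and of the $I_a$ are $O(n)$, by the Poincar\'e inequality. By the Cram\'er--Wold device, along a subsequence,
\begin{equation}\label{e:joint}
n^{-1/2}(F-\E_0F,\ I-\E_0I)\to(G,G')\quad\text{in law under }\Pp_0,
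\end{equation}
where $(G,G')$ is a centred Gaussian vector in $\mathbb R\times\mathbb R^L$. We may also assume that $(np-N^0)/\sqrt n$ converges.

\subsubsection{Step 3 -- changing the community sizes}

Consider deterministic sizes $N^0+u$ with $u/\sqrt n\to z$, and write $\Pp_u$ for the corresponding conditional law. Record the multigraph and the labels of its non-isolated vertices. This record determines $F$, as well as the number $\nu_a$ of non-isolated vertices with label $a$.

To compute the probability of a record, sum over the labels of the isolated vertices. The total rate of edges depends only on the community sizes, so all the terms are equal. Hence
\[
\Pp_u(\text{record})=\alpha(u)\,\gamma(\text{record})\prod_a\frac1{(N_a^0+u_a-\nu_a)!}
\]
for some functions $\alpha$ and $\gamma$.

Put $G_n':=(N^0-\nu-\E_0I)/\sqrt n$. Under $\Pp_0$, this is the second component in \eqref{e:joint}. It is also tight under $\Pp_u$, since $\nu$ has variance $O(n)$ and its mean is a Lipschitz function of the sizes. Furthermore, $\E_0I_a/n\to\iota_a:=p_ae^{-t(Qp)_a}>0$. Expanding the factorials, we obtain
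\[
\frac{\Pp_u(\text{record})}{\Pp_0(\text{record})}=c_n\exp\Big(-\sum_a\frac{z_aG'_{n,a}}{\iota_a}+o(1)\Big),
\]
uniformly when $G_n'$ stays in a bounded set, for some constants $c_n$.

By \eqref{e:joint} and tightness, the law of $((F-\E_0F)/\sqrt n,G_n')$ under $\Pp_u$ converges to the corresponding exponential tilt of the law of $(G,G')$. Such a tilt only shifts the mean of a Gaussian vector. Therefore, under $\Pp_u$,
\[
\frac{F-\E_0F}{\sqrt n}\to G+\lambda(z)\quad\text{in law},\qquad\lambda(z):=-\sum_a\frac{z_a}{\iota_a}\Cov(G,G'_a).
\]

\subsubsection{Concluding argument}

For i.i.d.\ labels, $(N-N^0)/\sqrt n$ converges in law to a Gaussian vector $G''$. Step 3 holds for every convergent sequence $u/\sqrt n$. Hence $(F-\E_0F)/\sqrt n$ converges in law to $G+\lambda(G'')$, with $G''$ independent of $G$. Since $\lambda$ is linear, this limit is normal.\qed

\subsection{Proof of Theorem \ref{t:two}}

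By Theorem \ref{t:sbm}, it suffices to show that $k=\lim k_n$ exists, and that it is positive and differentiable on $(\beta^{-2},\infty)$. We use side information, as in \cite{ACGP}.

Consider a Galton--Watson tree with Poisson$(s)$ offspring. The root has a uniform label, and each child copies the label of its parent with probability $(1+\beta)/2$. Reveal each label independently with probability $\epsilon\geq0$. The law of the posterior mean of the root label evolves with the depth by the belief propagation recursion, which is weakly continuous in the law and in $(s,\epsilon)$. We use two results on this recursion.
\begin{itemize}
\item By \cite[Theorem 1]{YP}, it has at most one non-trivial fixed point. For $\epsilon>0$, it converges to this fixed point whether or not the deepest generation is revealed.
\item For $\epsilon=0$, a non-trivial fixed point exists if and only if $s\beta^2>1$ \cite{EKPS}. By \cite[Theorem 1]{YP}, it is then the limit obtained by revealing the deepest generation.
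\end{itemize}
Let $\omega_{s,\epsilon}$ have the law of the non-trivial fixed point, and set $\omega_{s,0}=0$ if there is none. Let $\omega'_{s,\epsilon}$ be an independent copy.

Both $s$ and $\epsilon$ increase the available information, so $\E\omega_{s,\epsilon}^2$ is non-decreasing in each of them. As $(s',\epsilon)\to(s,0)$, every limit point of the law of $\omega_{s',\epsilon}$ is a fixed point for the parameters $(s,0)$. By monotonicity, it is non-trivial when $s\beta^2>1$. Uniqueness then gives, for every $s$,
\begin{equation}\label{e:cont}
\omega_{s',\epsilon}\to\omega_{s,0}\quad\text{in law as }(s',\epsilon)\to(s,0).
\end{equation}

Now reveal each label of the multigraph with probability $\epsilon>0$. Let $k_n(s,\epsilon)$ be the normalised relative entropy, conditional on the revealed labels and averaged over them. Then $n(k_n(s,\epsilon)-k_n(s))$ is the mutual information between these labels and $Y_s$. Hence
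\[
0\leq k_n(s,\epsilon)-k_n(s)\leq\epsilon\log2 .
\]
By \eqref{e:der},
\[
\partial_sk_n(s,\epsilon)=\frac{n-1}{2n}\,\E\,\phi\big(1+\beta\,\E[\theta_1\theta_2\,|\,Y_s,\text{ revealed labels}]\big).
\]

We bound this expectation on both sides using the convexity of $\phi$. It decreases if we observe only the balls of radius $r$ around vertices $1$ and $2$, with their revealed labels. It increases if we observe, in addition to all the data, the labels at distance at least $r$ from these two vertices.

For fixed $r$, the two labelled balls converge to independent copies of the first $r$ generations of the tree \cite{MNS}. Absent edges change the posterior weights inside the balls by a factor tending to $1$, because $n^{-1}\sum_j\theta_j\to0$. In each of the two bounds, the posterior mean of $\theta_1\theta_2$ thus converges to a product of two independent posterior means on the tree. The deepest generation is hidden in the first bound and revealed in the second. Letting $r\to\infty$, we obtain
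\[
\partial_sk_n(s,\epsilon)\to\tfrac12\,\E\phi(1+\beta\omega_{s,\epsilon}\omega'_{s,\epsilon}).
\]

Integrate over $s$ and let $\epsilon\to0$. By \eqref{e:cont},
\[
k_n(t)\to k(t)=\frac12\int_0^t\E\phi(1+\beta\omega_{s,0}\omega'_{s,0})\,ds .
\]
The integrand is non-negative, continuous by \eqref{e:cont}, and positive for $s\beta^2>1$. This proves the claim.\qed

\end{document}
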